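\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\cris}{\mathrm{cris}}

\title{On integral Chow motives without cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every prime $p$, we construct a nonzero Chow motive over $\C$, with integer
coefficients and killed by a power of $p$, whose integral singular cohomology is
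zero. The Betti realization is therefore not conservative on integral Chow
motives. Reduction modulo $p$ gives a nonzero motive over a finite field with
neither $\ell$-adic nor crystalline cohomology. We deduce that such phantom
motives exist over every field.

\begin{center}\textbf{R\'esum\'e}\end{center}

Pour tout nombre premier $p$, on construit un motif de Chow non nul sur $\C$, \`a
coefficients entiers et annul\'e par une puissance de $p$, dont la cohomologie
singuli\`ere enti\`ere est nulle. Sa r\'eduction modulo $p$ est non nulle et n'a
ni cohomologie $\ell$-adique ni cohomologie cristalline. Il existe ainsi des
motifs fant\^omes sur tout corps.
\end{abstract}
\bigskip

Let $Y$ be a smooth projective complex variety of dimension $d$. Correspondences
act on singular cohomology through a ring homomorphism
$$CH^d(Y\times Y)\to \mathrm{End}\,H^*(Y(\C),\Z).$$
A nonzero projector $\pi$ in the kernel defines a nonzero Chow motive $(Y,\pi)$
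without cohomology, called a \emph{phantom}. With rational coefficients, phantoms
are expected not to exist. This is a case of the conservativity conjecture
(cf.~\cite{An}, \cite{Ay}), and Kimura \cite{K} proved it for varieties dominated
by a product of curves.

We study the same question with integer coefficients. Gorchinskiy and Orlov
\cite{GO} found nonzero Chow motives which are killed by an integer, and Vishik
\cite{Vi} developed the theory of these torsion motives. The examples of
\cite{GO} come from torsion in the cohomology of a surface, and they are detected
by it. In Voevodsky's triangulated category, the cone of the Bott element
$\Z/p\to\Z/p(1)$ is a nonzero object with zero Betti realization, but it is not a
Chow motive. A related problem is to compare cohomological and Chow-theoretic
decompositions of the diagonal (cf.~\cite{Voi}, \cite{O}); it concerns
homologically trivial correspondences which need not be projectors. As far as we
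know, no phantom Chow motive has been constructed before.

In this article we show that
\begin{center}
\textit{phantom Chow motives with integer coefficients exist over every field.}
\end{center}
For each prime $p$ we obtain one over $\C$ which is killed by a power of $p$. It
is a direct summand of the motive of $X^n$, where $X$ is an explicit surface
defined over a number field and $n\leq 16$; for $p\geq 7$ one can take $n=9$
(Theorem~\ref{main}). For $p=2$ and $p=3$ the surface $X$ is bielliptic.

The proof compares two cohomology theories which satisfy the K\"unneth formula:
the cohomology of $X$ with coefficients in $\Fp$, and the Hodge cohomology of its
reduction modulo $p$. If the second has larger dimension, a suitable idempotent
of the symmetric group, acting on a power of $X$, kills the first and does not
kill the second (Section~\ref{comparison}). This use of idempotents comes from
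stable homotopy theory, where J.~Smith introduced it to construct finite
complexes with vanishing Morava $K$-theory (cf.~\cite{R}, Appendix~C). The
surfaces to which we apply it (Section~\ref{example}) are variants of Igusa's
surface \cite{I}. For the cohomology of bielliptic surfaces in small
characteristic, see also W.~Lang \cite{L}.

\section{Notation and background}

\subsection{Notation}

For a field $F$, we write $\bar F$ for an algebraic closure. Varieties are
equidimensional, but not necessarily connected. For an abelian group $A$, we
write $A\{p\}$ for its $p$-primary torsion subgroup.

Throughout, $p$ is a prime, $K$ is a number field, $R$ is the local ring of the
ring of integers of $K$ at a prime above $p$, and $k$ is the residue field of
$R$. If $\mathcal X$ is an $R$-scheme, $X$ denotes its generic fibre, $X_k$ its
special fibre, and $\bar X=X\times_K\bar K$.

A \emph{super vector space} is a finite-dimensional $\Z/2$-graded vector space.
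It has dimension $(a|b)$ if its even part has dimension $a$ and its odd part has
dimension $b$. The symmetric group $\Sn$ acts on its $n$-th tensor power with the
Koszul sign rule.

\subsection{Background on Chow motives}\label{motives}

We refer to \cite{An}, Chapter~4, for Chow motives. Their coefficients are
integers unless otherwise stated. We write $h(X)$ for the motive of a smooth
projective variety $X$, and $(X,\pi)$ for the direct summand defined by a
projector $\pi$. The group $\Sn$ acts on $h(X)^{\otimes n}=h(X^n)$ through the
graphs of the permutations of the factors.

We use three cohomology theories with coefficients in a field of characteristic
$p$. For a variety $X$ over $K$, we use \'etale cohomology $H^*(\bar X,\Fp)$. For
a variety $Y$ over a perfect field of characteristic $p$, we use de Rham
cohomology $H^*_{\dR}(Y)$ and Hodge cohomology
$$H^m_{\Hdg}(Y)=\bigoplus_{i+j=m}H^j(Y,\Omega^i_Y).$$
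Each of them has a K\"unneth formula, Poincar\'e duality, and cycle classes on
Chow groups compatible with pull-back, push-forward and products (see \cite{CR}
for Hodge cohomology, and \cite{Gr}, \cite{GM} for de Rham and crystalline
cohomology). Each therefore defines an additive symmetric monoidal functor from
Chow motives, with coefficients in $\Z$ or $\Zp$, to super vector spaces. We
denote the values of these functors by $H^*(\bar M,\Fp)$, $H^*_{\dR}(M)$ and
$H^*_{\Hdg}(M)$. Correspondences also act on $\ell$-adic cohomology and on
crystalline cohomology with coefficients in the ring $W$ of Witt vectors.

\begin{df}
A Chow motive $P$ over a field $F$ is a \emph{phantom} if:
\begin{itemize}
\item[(i)] $P_{\bar F}\neq 0$;
\item[(ii)] $H^*(P_{\bar F},\Z_\ell)=0$ for every prime
$\ell\neq\mathrm{char}\,F$;
\item[(iii)] when $\mathrm{char}\,F>0$, also $H^*_{\cris}(P_{\bar F}/W)=0$.
\end{itemize}
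\end{df}

For $F=\C$, condition (ii) is equivalent to the vanishing of integral singular
cohomology. Chow groups inject under an extension of algebraically closed fields,
so a phantom remains a phantom over every extension of $F$.

For a smooth projective $R$-scheme $\mathcal X$, there is a specialization map
$$\mathrm{sp}:CH^*(X)\to CH^*(X_k)$$
(\cite{F}, \S20.3). It commutes with pull-back, push-forward, products and finite
extension of $K$. In particular it respects composition and tensor product of
correspondences. It sends the graph of an $R$-morphism to the graph of its
reduction. A motive $M=(X,\rho)$ thus has a \emph{reduction}
$M_k=(X_k,\mathrm{sp}\,\rho)$.

\subsection{Background on symmetric groups}\label{symmetric}

Let $\lambda=(\lambda_1\geq\dots\geq\lambda_r>0)$ be a partition of $n$, and put
$\lambda_i=0$ for $i>r$. Let $\chi_\lambda:\Sn\to\Z$ be the corresponding
irreducible character and let $H_\lambda$ be the product of the hook lengths of
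$\lambda$. By the hook length formula, the central idempotent attached to
$\chi_\lambda$ is
$$e_\lambda=\frac1{H_\lambda}\sum_{g\in\Sn}\chi_\lambda(g)\,g\ \in\ \Q[\Sn].$$
The partition $\lambda$ is a \emph{$p$-core} if none of its hook lengths is
divisible by $p$. In that case $e_\lambda\in\Zp[\Sn]$.

If $\beta_i=\lambda_i+r-i$, the hook lengths in the $i$-th row are the elements
of the set
\begin{equation}\label{hooks}
\{1,\dots,\beta_i\}\setminus\{\beta_i-\beta_j\ :\ i<j\leq r\}.
\end{equation}

Finally, for a super vector space $V$ of dimension $(a|b)$ over $\Q$, one has
(\cite{BR}; \cite{D}, Corollaire~1.9)
\begin{equation}\label{hookthm}
e_\lambda V^{\otimes n}=0\quad\Longleftrightarrow\quad\lambda_{a+1}>b.
\end{equation}

\section{Comparison between \'etale cohomology and the Hodge cohomology of the
reduction}\label{comparison}

This section is devoted to the following criterion.

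\begin{theo}\label{criterion}
Let $\mathcal X$ be a smooth projective $R$-scheme and let $M=(X,\rho)$ be a
direct summand of $h(X)$. Let $(a|b)$ be the dimension of $H^*(\bar M,\Fp)$ and
let $(a'|b')$ be the dimension of $H^*_{\Hdg}(M_k)$. Assume that:
\begin{itemize}
\item[(i)] there is a surjective morphism from a product of smooth projective
curves onto $\bar X$;
\item[(ii)] $a'\geq a$, $b'\geq b$ and $a'+b'>a+b$.
\end{itemize}
Then there is a $p$-core $\lambda$ such that
\begin{equation}\label{separate}
\lambda_{a+1}>b\qquad\text{and}\qquad\lambda_{a'+1}\leq b'.
\end{equation}
For any such $p$-core, of size $n$, the idempotent $e_\lambda$ defines a direct
summand $P$ of $M^{\otimes n}$ with integer coefficients. The motive $P$ is a
phantom, it is killed by a power of $p$, and $H^*_{\Hdg}(P_k)\neq0$.
\end{theo}

To pass from coefficients in $\Zp$ to coefficients in $\Z$, we need a theorem of
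Kimura.

\begin{theo}[\cite{K}, \S\S4--7]\label{kimura}
Let $Y$ be a smooth projective variety of dimension $d$ over $\bar K$, which is
the image of a product of smooth projective curves under a surjective morphism.
A projector in $CH^d(Y\times Y)\otimes\Q$ which acts as zero on $H^*(Y,\Q_p)$ is
zero.
\end{theo}

We first check that, for a $p$-core, the equivalence (\ref{hookthm}) remains true
in characteristic $p$.

\begin{prop}\label{modp}
Let $\lambda$ be a $p$-core of size $n$, and let $V$ be a super vector space of
dimension $(a|b)$ over a field $F$ of characteristic $p$. Then
$e_\lambda V^{\otimes n}=0$ if and only if $\lambda_{a+1}>b$.
\end{prop}

\begin{proof}
Write $V=L\otimes F$, where $L$ is a free $\Z/2$-graded $\Zp$-module of rank
$(a|b)$. Let $\Sn$ act on $L^{\otimes n}$ with the Koszul sign rule. Since
$e_\lambda$ is an idempotent of $\Zp[\Sn]$, the module $e_\lambda L^{\otimes n}$
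is a direct summand of $L^{\otimes n}$. It is therefore free, and its formation
commutes with extension of scalars. Hence
$$\dim_F e_\lambda V^{\otimes n}=\mathrm{rank}\ e_\lambda L^{\otimes n}
=\dim_\Q e_\lambda(L\otimes\Q)^{\otimes n},$$
and (\ref{hookthm}) applies. This argument includes the case $p=2$.
\end{proof}

\begin{lem}\label{core}
For all integers $a,b\geq0$, there is a $p$-core $\lambda$ with
$\lambda_{a+1}=b+1$ and $\lambda_{a+2}\leq b$.
\end{lem}

\begin{proof}
Put $\lambda_i=\max\{0,\ b+1+(p-1)(a+1-i)\}$ for $i\geq1$. The two conditions
hold. Let $r$ be the number of nonzero parts. Then $1\leq\lambda_r\leq p-1$ and
$\beta_i=\lambda_r+p(r-i)$. The multiples of $p$ in $\{1,\dots,\beta_i\}$ are
$p,2p,\dots,(r-i)p$. These are exactly the differences $\beta_i-\beta_j$ with
$i<j\leq r$. By (\ref{hooks}), no hook length is divisible by $p$.
\end{proof}

The next two lemmas give a test for the vanishing of cohomology and a test for
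the nonvanishing of a motive.

\begin{lem}\label{nakayama}
Let $Q$ be a Chow motive with coefficients in $\Z$ or $\Zp$.
\begin{itemize}
\item[(i)] If $Q$ is defined over $K$ and $H^*(\bar Q,\Fp)=0$, then
$H^*(\bar Q,\Z_p)=0$.
\item[(ii)] If $Q$ is defined over $\bar k$ and $H^*_{\dR}(Q)=0$, then
$H^*_{\cris}(Q/W)=0$.
\end{itemize}
\end{lem}

\begin{proof}
For a smooth projective variety $Y$ over $K$, respectively over $\bar k$, the
universal coefficient sequence gives an injection
$$H^m(\bar Y,\Z_p)/p\hookrightarrow H^m(\bar Y,\Fp),\qquad\text{respectively}\quad
H^m_{\cris}(Y/W)/p\hookrightarrow H^m_{\dR}(Y).$$
These maps commute with correspondences, so they are also injective for $Q$. The
modules $H^m(\bar Q,\Z_p)$ and $H^m_{\cris}(Q/W)$ are finitely generated, and we
conclude by Nakayama's lemma.
\end{proof}

\begin{lem}\label{nonzero}
Let $\mathcal Y$ be a smooth projective $R$-scheme and let $Q=(Y,\pi)$. If
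$H^*_{\Hdg}(Q_k)\neq0$, then $Q$ is nonzero over $\bar K$ and $Q_k$ is nonzero
over $\bar k$.
\end{lem}

\begin{proof}
Hodge cohomology commutes with extension of the ground field, so
$\mathrm{sp}\,\pi$ is nonzero over $\bar k$. Suppose that $\pi$ vanishes over
$\bar K$. It then vanishes over a finite extension $K'$ of $K$. Specializing at a
prime of $K'$ above the maximal ideal of $R$, we find that $\mathrm{sp}\,\pi$
vanishes over a finite extension of $k$. This is a contradiction.
\end{proof}

\paragraph{Proof of Theorem \ref{criterion}.}
Let $\lambda$ be as in Lemma~\ref{core}. If $a'>a$, then
$\lambda_{a'+1}\leq b\leq b'$. If $a'=a$, then $b'>b$ and
$\lambda_{a'+1}=b+1\leq b'$. Thus (\ref{separate}) holds.

Now let $\lambda$ be any $p$-core satisfying (\ref{separate}), and let $n$ be its
size. Put $Y=X^n$ and $A=CH^{\dim Y}(Y\times Y)$. The projector
$\rho^{\otimes n}$ commutes with $\Sn$, so
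$$\pi=e_\lambda\circ\rho^{\otimes n}\ \in\ A\otimes\Zp$$
is a projector. By the K\"unneth formula, its image in $H^*(\bar Y,\Fp)$ is
$$e_\lambda\,H^*(\bar M,\Fp)^{\otimes n}.$$
This space is zero by Proposition~\ref{modp}, since $\lambda_{a+1}>b$. By
Lemma~\ref{nakayama}, $\pi$ acts as zero on $H^*(\bar Y,\Z_p)$, and hence on
$H^*(\bar Y,\Q_p)$.

We next show that $\pi$ comes from an integral projector. By (i) and
Theorem~\ref{kimura}, the image of $\pi$ in
$CH^*(\bar Y\times\bar Y)\otimes\Q$ is zero. Rational Chow groups inject under
algebraic field extensions, so $\pi$ is a torsion element of $A\otimes\Zp$. The
map $A\to A\otimes\Zp$ induces a bijection from the ideal $A\{p\}$ onto the
torsion subgroup of $A\otimes\Zp$, and this bijection respects products. We may
therefore regard $\pi$ as a projector in $A\{p\}$. For the same reason, the
identities $\pi\rho^{\otimes n}=\rho^{\otimes n}\pi=\pi$ hold in $A$.

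Put $P=(Y,\pi)$. It is a direct summand of $M^{\otimes n}$, killed by a power of
$p$. It follows that $H^*(\bar P,\Z_\ell)=0$ for $\ell\neq p$, and we have already
seen that $H^*(\bar P,\Z_p)=0$.

It remains to show that $\bar P\neq0$. With coefficients in $\Zp$, we have
$\mathrm{sp}\,\pi=e_\lambda\circ(\mathrm{sp}\,\rho)^{\otimes n}$. Hence
$$H^*_{\Hdg}(P_k)=e_\lambda\,H^*_{\Hdg}(M_k)^{\otimes n}.$$
This space is nonzero by Proposition~\ref{modp}, since $\lambda_{a'+1}\leq b'$.
Lemma~\ref{nonzero} completes the proof. \qed

\begin{rem}
For $M=h(X)$, both $a-b$ and $a'-b'$ are equal to the Euler characteristic of
$\bar X$. Condition (ii) then reduces to the inequality $a'+b'>a+b$. By
\cite{BMS}, Theorem~1.1, and the Hodge--de Rham spectral sequence, one always has
$$\dim H^m(\bar X,\Fp)\ \leq\ \dim H^m_{\dR}(X_k)\ \leq\ \dim H^m_{\Hdg}(X_k).$$
So (ii) holds whenever this spectral sequence fails to degenerate at $E_1$ for
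$X_k$. Without condition (i), the proof still gives a nonzero motive with
coefficients in $\Zp$ and with zero $p$-adic \'etale cohomology. We do not use
\cite{BMS} below: in our example the dimensions can be estimated directly.
\end{rem}

\section{The example}\label{example}

For each prime $p$, we now construct a surface whose motive has a direct summand
satisfying the hypotheses of Theorem~\ref{criterion}.

\begin{rem}
A torsion phantom $(Y,\pi)$ over $\C$ cannot be detected by divisors, by cycles of
codimension two, or by zero-cycles on $Y$. Indeed, $\pi_*CH^i(Y)$ is a torsion
group, and Bloch's map
$$CH^i(Y)_{\mathrm{tors}}\to H^{2i-1}(Y(\C),\Q/\Z)$$
commutes with correspondences. This map is injective for $i=1$ and $i=\dim Y$
\cite{Bl}, and for $i=2$ \cite{MS}.
\end{rem}

Put $q=p$ if $p$ is odd, and $q=4$ if $p=2$. Let $G=\Z/q$, and let $\Phi_q$ be
the $q$-th cyclotomic polynomial, of degree $\varphi(q)$. The construction has
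three steps.
\begin{enumerate}
\item We take a curve $C$ with an action of $G$, and an elliptic curve $E$ on
which $G$ acts by translations. We require the action on $E$ to remain free
modulo $p$. The surface $X=(C\times E)/G$ then has good reduction.
\item We choose $C$ so that its first cohomology group modulo $p$ has only one
invariant line. In characteristic $p$, each of the two spaces $H^0(\Omega^1)$ and
$H^1(\mathcal O)$ of the curve has an invariant line, because $G$ is a $p$-group.
This makes the Hodge cohomology of $X_k$ larger than the \'etale cohomology of
$\bar X$.
\item We remove from $h(X)$ the part which comes from $E/G$, and we apply
Theorem~\ref{criterion} to the remaining summand.
\end{enumerate}

\subsection{Cohomology of the quotient surfaces}\label{surfaces}

Let $\mathcal C$ be a smooth projective curve over $R$ with geometrically
connected fibres of genus $\varphi(q)/2$. Let $\sigma$ be an automorphism of
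$\mathcal C$ with $\sigma^q=1$. Let $\mathcal E$ be an elliptic curve over $R$,
and let $t\in\mathcal E(R)$ satisfy $qt=0$. We assume that:
\begin{itemize}
\item[(a)] $\sigma$ fixes a section of $\mathcal C$ over $R$;
\item[(b)] a primitive $q$-th root of unity is an eigenvalue of $\sigma$ on
$H^0(\bar C,\Omega^1)$;
\item[(c)] the image of $t$ in $E_k(k)$ has order exactly $q$.
\end{itemize}

\begin{lem}\label{invariants}
The spaces $H^1(\bar C,\Fp)^\sigma$ and $H^1_{\dR}(C_k)^\sigma$ have dimension
one.
\end{lem}

\begin{proof}
Choose an embedding $\bar K\subset\C$. The characteristic polynomial of $\sigma$
on $H^1(C(\C),\Q)$ has degree $\varphi(q)$, so it is $\Phi_q$ by (b). Hence
$\Phi_q(\sigma)$ is zero as an endomorphism of the Jacobian of $C$. It is then
zero on the abelian scheme $\mathrm{Pic}^0_{\mathcal C/R}$, and so on the
Jacobian of $C_k$.

Let $(B,L)$ be either $(\Z_p,H^1(\bar C,\Z_p))$ or $(W,H^1_{\cris}(C_k/W))$, where
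$W=W(k)$. In both cases $L$ is a free $B$-module of rank $\varphi(q)$, and
$\sigma$ makes it a module over $B'=B[T]/(\Phi_q)$. The polynomial $\Phi_q(T+1)$
is Eisenstein over $B$, so $B'$ is a discrete valuation ring. The $B'$-module $L$
is torsion-free of rank one, and hence free. Therefore
$$L/pL\simeq (B/p)[T]/(T-1)^{\varphi(q)},$$
and the kernel of $T-1$ on this space has dimension one. Since the cohomology of a
curve has no torsion, $L/pL$ is $H^1(\bar C,\Fp)$ in the first case and
$H^1_{\dR}(C_k)$ in the second.
\end{proof}

Let the generator of $G$ act on $\mathcal C\times_R\mathcal E$ by
$(c,e)\mapsto(\sigma c,e+t)$. By (c), the action is free on both fibres. The
quotient
$$\mathcal X=(\mathcal C\times_R\mathcal E)/G$$
is thus smooth and projective over $R$, and its formation commutes with base
change. Let $\mathcal E'=\mathcal E/\langle t\rangle$ and let
$f:\mathcal X\to\mathcal E'$ be the natural morphism. Its pull-back by the \'etale
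$G$-covering $\mathcal E\to\mathcal E'$ is the projection
$\mathcal C\times_R\mathcal E\to\mathcal E$. By (a), $f$ has a section $s$.

\begin{prop}\label{dimensions}
There is a decomposition
\begin{equation}\label{decomp}
h(X)\simeq h(E')\oplus h(E')(-1)\oplus N
\end{equation}
in which the motive $N$ has the following properties:
\begin{itemize}
\item[(i)] $H^*(\bar N,\Fp)$ has dimension $(2|2)$;
\item[(ii)] $H^*_{\Hdg}(N_k)$ has dimension $(c|c)$ with $c\geq4$;
\item[(iii)] $H^*_{\dR}(N_k)$ has dimension $(c'|c')$ with $c'\leq2$.
\end{itemize}
\end{prop}

\begin{proof}
Consider the morphisms of motives
$$h(E')\oplus h(E')(-1)\xrightarrow{\ (f^*,\,s_*)\ }h(X)
\xrightarrow{\ (s^*,\,f_*)\ }h(E')\oplus h(E')(-1).$$
We have $s^*f^*=1$, $f_*s_*=1$ and $f_*f^*=0$. The composite is thus a triangular
matrix with identities on the diagonal, and it is invertible. This gives
(\ref{decomp}). By specialization we obtain the corresponding decomposition of
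$h(X_k)$.

Fix one of the three cohomology theories, and let $h^m$ be the dimension of the
$m$-th cohomology group of the surface, $\bar X$ or $X_k$ as appropriate. We have
$\sum(-1)^mh^m=0$. For \'etale cohomology, this holds because $\bar X$ has the
finite \'etale covering $\bar C\times\bar E$, whose Euler characteristic is zero.
For Hodge cohomology, it follows because each $\chi(\Omega^i)$ has the same value
on the two fibres of $\mathcal X$. For de Rham cohomology, it then follows from
the Hodge--de Rham spectral sequence. By duality $h^3=h^1$, so the cohomology of
the surface has dimension $(2h^1|2h^1)$. Each of the first two summands in
(\ref{decomp}) contributes $(2|2)$. The contribution of $N$ is therefore
$$(2h^1-4\,|\,2h^1-4),$$
and it remains to estimate $h^1$ in each theory.

\begin{enumerate}
\item \emph{\'Etale cohomology.} The sheaf $R^1f_*\Fp$ on $\bar E'$ is the local
system associated with the $G$-module $H^1(\bar C,\Fp)$ and the connected covering
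$\bar E\to\bar E'$. The Leray spectral sequence gives an exact sequence
$$0\to H^1(\bar E',\Fp)\to H^1(\bar X,\Fp)\to H^1(\bar C,\Fp)^\sigma
\to H^2(\bar E',\Fp).$$
The last map is zero because $f$ has a section. By Lemma~\ref{invariants},
$h^1=3$.

\item \emph{Hodge cohomology.} By \'etale descent,
$$H^0(X_k,\Omega^1)=H^0(C_k,\Omega^1)^\sigma\oplus H^0(E_k,\Omega^1).$$
Flat base change and descent give
$H^0(E'_k,R^1f_*\mathcal O)=H^1(C_k,\mathcal O)^\sigma$. Since
$H^2(E'_k,\mathcal O)=0$, the Leray spectral sequence gives an exact sequence
$$0\to H^1(E'_k,\mathcal O)\to H^1(X_k,\mathcal O)\to
H^1(C_k,\mathcal O)^\sigma\to0.$$
The spaces $H^0(C_k,\Omega^1)$ and $H^1(C_k,\mathcal O)$ are nonzero, and
$(\sigma-1)^q=\sigma^q-1=0$ on each of them. So each contains a nonzero invariant
vector. Hence $h^1\geq2+2=4$.

\item \emph{De Rham cohomology.} The Hochschild--Serre spectral sequences of the
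coverings $E_k\to E'_k$ and $C_k\times E_k\to X_k$ give exact sequences
$$H^1(G,k)\to H^1_{\dR}(E'_k)\to H^1_{\dR}(E_k)^G\to H^2(G,k),$$
$$H^1(G,k)\to H^1_{\dR}(X_k)\to H^1_{\dR}(C_k)^G\oplus H^1_{\dR}(E_k)^G
\to H^2(G,k).$$
Pull-back maps the first sequence to the second, and it is the identity on the
outer terms. Let $\xi\in H^1_{\dR}(X_k)$ have image of the form $(0,\xi_E)$. Then
$\xi_E$ maps to zero in $H^2(G,k)$, so it comes from a class
$\eta\in H^1_{\dR}(E'_k)$. The difference $\xi-f^*\eta$ comes from $H^1(G,k)$, and
hence lies in the image of $f^*$. Thus the kernel of
$H^1_{\dR}(X_k)\to H^1_{\dR}(C_k)^G$ is contained in $f^*H^1_{\dR}(E'_k)$. By
Lemma~\ref{invariants}, $h^1\leq2+1=3$. \qedhere
\end{enumerate}
\end{proof}

\subsection{Explicit construction}

\begin{prop}\label{existence}
For every prime $p$, there are $K$ and $R$ over which one can find
$(\mathcal C,\sigma,\mathcal E,t)$ as in Section~\ref{surfaces}, satisfying
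\textup{(a)}, \textup{(b)} and \textup{(c)}.
\end{prop}

\begin{proof}
Suppose that $p$ is odd, and let $K$ contain a primitive $p$-th root of unity
$\zeta$. For $j\in\Z/p$, put $c_j=(\zeta^j-1)/(\zeta-1)\in R$. The image of $c_j$
in $k$ is $j$, so these $p$ elements have distinct reductions. The equation
$$y^2=\prod_{j\in\Z/p}(x-c_j)$$
therefore defines a smooth projective curve $\mathcal C$ over $R$, of genus
$(p-1)/2$. Since $\zeta c_j+1=c_{j+1}$, the formula
$$\sigma(x,y)=(\zeta x+1,\,y)$$
defines an automorphism of order $p$. It fixes the section at infinity and
multiplies $dx/y$ by $\zeta$.

Suppose that $p=2$, and let $K$ contain $i=\sqrt{-1}$. Take the elliptic curve
$y^2=x^3-x$, with the automorphism $\sigma(x,y)=(-x,iy)$ of order $4$. It fixes
the origin and multiplies $dx/y$ by $i$. The $j$-invariant is an integer, so
after enlarging $K$ the curve has good reduction over $R$. Let $\mathcal C$ be
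its smooth model. The automorphism $\sigma$ extends to $\mathcal C$ by the N\'eron
mapping property.

In both cases, choose an ordinary elliptic curve over a finite field of
characteristic $p$. After enlarging $K$, we may lift a Weierstrass equation of
this curve to $R$, and we obtain an elliptic curve $\mathcal E$. The group
$E_k(\bar k)$ contains a point of order $q$. The scheme $\mathcal E[q]$ is finite
and flat over $R$, so after enlarging $K$ again this point lifts to a section $t$
of $\mathcal E[q]$.
\end{proof}

We use the following partitions.
\begin{equation}\label{table}
\begin{array}{c|c|c|l}
p&\lambda&n&\text{hook lengths that occur}\\ \hline
2&(5,4,3,2,1)&15&1,3,5,7,9\\
3&(7,5,3,1)&16&1,2,4,5,7,8,10\\
5&(6,3,3)&12&1,2,3,4,6,7,8\\
\geq7&(3,3,3)&9&1,2,3,4,5
\end{array}
\end{equation}
In each row, $\lambda$ is a $p$-core of size $n$ with $\lambda_3=3$. We can now
prove the result announced at the beginning.

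\begin{theo}\label{main}
Let $p$ be a prime. Let $\mathcal X$ be the surface obtained from
Proposition~\ref{existence}, let $N$ be the summand of $h(X)$ given by
Proposition~\ref{dimensions}, and let $\lambda$ and $n$ be as in
\textup{(\ref{table})}. Then $e_\lambda$ defines a direct summand $P$ of
$N^{\otimes n}$, and hence of $h(X^n)$, which has integer coefficients and is
killed by a power of $p$. Moreover:
\begin{itemize}
\item[(i)] $P$ is a phantom over $K$; in particular, for every embedding
$K\subset\C$, the motive $P_\C$ is nonzero and its integral singular cohomology
is zero;
\item[(ii)] $P_k$ is a phantom over the finite field $k$;
\item[(iii)] over every field of characteristic $0$ or $p$, there is a phantom
killed by a power of $p$.
\end{itemize}
\end{theo}

\begin{proof}
The surface $\bar X$ is a quotient of $\bar C\times\bar E$. By
Proposition~\ref{dimensions}, the motive $N$ satisfies the hypotheses of
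Theorem~\ref{criterion}, with $(a|b)=(2|2)$ and $(a'|b')=(c|c)$, $c\geq4$. We have
$\lambda_3=3>2$ and $\lambda_{c+1}\leq3\leq c$, so (\ref{separate}) holds.
Theorem~\ref{criterion} gives the motive $P$ and assertion (i).

The same theorem gives $H^*_{\Hdg}(P_k)\neq0$, so $P_k$ is nonzero over $\bar k$
by Lemma~\ref{nonzero}. It is killed by a power of $p$, so its $\ell$-adic
cohomology vanishes for $\ell\neq p$. Moreover,
$$H^*_{\dR}(P_k)=e_\lambda\,H^*_{\dR}(N_k)^{\otimes n}.$$
The space $H^*_{\dR}(N_k)$ has dimension $(c'|c')$ with $c'\leq2$, and
$\lambda_{c'+1}\geq3>c'$. Thus $H^*_{\dR}(P_k)=0$ by Proposition~\ref{modp}. By
Lemma~\ref{nakayama}, the crystalline cohomology of $P_k$ over $\bar k$ is zero.
This proves (ii).

For (iii), it suffices to treat the fields $\Q$ and $\Fp$. Write $P=(Y,\pi)$ and
regard $Y$ as a smooth projective variety over $\Q$. The push-forward of $\pi$ by
the open and closed immersion $Y\times_KY\to Y\times_\Q Y$ is a projector, killed
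by a power of $p$. Over $\bar\Q$, the motive it defines is the direct sum of the
base changes of $P$ by the embeddings $K\to\bar\Q$. It is therefore a phantom over
$\Q$. The same argument applies to $P_k$ and the extension $k/\Fp$.
\end{proof}

\begin{cor}
The Betti realization is not conservative on Chow motives over $\C$ with
coefficients in $\Z$, nor with coefficients in $\Fp$ for any prime $p$. More
precisely, write $P_\C=(Y,\pi)$. Then $\pi$ is a torsion projector with the
following properties:
\begin{itemize}
\item[(i)] its class in $H^*((Y\times Y)(\C),\Z)$ is zero;
\item[(ii)] for every $m\geq1$, the external power $\pi^{\otimes m}$ is nonzero in
the Chow group modulo $p$.
\end{itemize}
\end{cor}

\begin{proof}
The cycle $\pi$ is the image of the diagonal under the projector
${}^t\pi\otimes\pi$ of $Y\times Y$. By the K\"unneth formula, this projector acts
as zero on cohomology with coefficients in $\Fp$. It is killed by a power of $p$,
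so it acts as zero on integral cohomology by Lemma~\ref{nakayama}. This proves
(i).

The Hodge cohomology of $P_k^{\otimes m}$ is $H^*_{\Hdg}(P_k)^{\otimes m}\neq0$.
By Lemma~\ref{nonzero}, the projector $\varpi=\pi^{\otimes m}$ is nonzero over
$\bar K$, and hence over $\C$. Choose $r$ with $p^r\varpi=0$. If $\varpi=p\gamma$,
then $\varpi=\varpi^{r+1}=p^r\gamma^r\varpi=0$, which is absurd. This proves (ii).

The morphism $P_\C\to0$ thus induces an isomorphism on cohomology, but it is not
an isomorphism of motives, with coefficients in either $\Z$ or $\Fp$.
\end{proof}

\begin{rem}
Our motives are torsion, so they do not bear on the conservativity conjecture or
on Voevodsky's nilpotence conjecture \cite{Voe}, which concern rational
coefficients. In characteristic $p$, the method produces only $p$-primary
phantoms. We do not know whether there is a phantom over $\bar{\mathbb F}_p$ which
is killed by an integer prime to $p$.
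\end{rem}

\begin{thebibliography}{BMS}

\bibitem[An]{An} Y.~Andr\'e, \emph{Une introduction aux motifs (motifs purs,
motifs mixtes, p\'eriodes)}, Panoramas et Synth\`eses \textbf{17}, Soc. Math.
France, Paris, 2004.

\bibitem[Ay]{Ay} J.~Ayoub, \emph{Motives and algebraic cycles: a selection of
conjectures and open questions}, Hodge theory and $L^2$-analysis, Adv. Lect.
Math. \textbf{39}, Int. Press, 2017, 87--125.

\bibitem[BR]{BR} A.~Berele and A.~Regev, \emph{Hook Young diagrams with
applications to combinatorics and to representations of Lie superalgebras}, Adv.
Math. \textbf{64} (1987), 118--175.

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic
Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018), 219--397.

\bibitem[Bl]{Bl} S.~Bloch, \emph{Torsion algebraic cycles and a theorem of
Roitman}, Compositio Math. \textbf{39} (1979), 107--127.

\bibitem[CR]{CR} A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images
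of the structure sheaf in positive characteristic}, Algebra Number Theory
\textbf{5} (2011), 693--775.

\bibitem[D]{D} P.~Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J.
\textbf{2} (2002), 227--248.

\bibitem[F]{F} W.~Fulton, \emph{Intersection theory}, second edition, Springer,
Berlin, 1998.

\bibitem[GM]{GM} H.~Gillet and W.~Messing, \emph{Cycle classes and Riemann--Roch
for crystalline cohomology}, Duke Math. J. \textbf{55} (1987), 501--538.

\bibitem[GO]{GO} S.~Gorchinskiy and D.~Orlov, \emph{Geometric phantom
categories}, Publ. Math. IH\'ES \textbf{117} (2013), 329--349.

\bibitem[Gr]{Gr} M.~Gros, \emph{Classes de Chern et classes de cycles en
cohomologie de Hodge--Witt logarithmique}, M\'em. Soc. Math. France \textbf{21}
(1985).

\bibitem[I]{I} J.~Igusa, \emph{On some problems in abstract algebraic geometry},
Proc. Nat. Acad. Sci. U.S.A. \textbf{41} (1955), 964--967.

\bibitem[K]{K} S.-I.~Kimura, \emph{Chow groups are finite dimensional, in some
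sense}, Math. Ann. \textbf{331} (2005), 173--201.

\bibitem[L]{L} W.~E.~Lang, \emph{Quasi-elliptic surfaces in characteristic
three}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{12} (1979), 473--500.

\bibitem[MS]{MS} A.~S.~Merkurjev and A.~A.~Suslin, \emph{$K$-cohomology of
Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR
Ser. Mat. \textbf{46} (1982), 1011--1046.

\bibitem[O]{O} J.~C.~Ottem, \emph{A remark on cohomological and Chow
decompositions of the diagonal}, preprint (2026), arXiv:2611.31152.

\bibitem[R]{R} D.~C.~Ravenel, \emph{Nilpotence and periodicity in stable homotopy
theory}, Ann. of Math. Stud. \textbf{128}, Princeton Univ. Press, 1992.

\bibitem[Vi]{Vi} A.~Vishik, \emph{Torsion motives}, Int. Math. Res. Not. (2023).

\bibitem[Voe]{Voe} V.~Voevodsky, \emph{A nilpotence theorem for cycles
algebraically equivalent to zero}, Int. Math. Res. Not. (1995), no.~4, 187--198.

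\bibitem[Voi]{Voi} C.~Voisin, \emph{On the universal $CH_0$ group of cubic
hypersurfaces}, J. Eur. Math. Soc. \textbf{19} (2017), 1619--1653.

\end{thebibliography}
\end{document}
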